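\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[total={7in, 9in},centering]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\Omega}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{\partial\overline{\partial}}
\newcommand{\zb}{\overline{z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\tpsi}{\widetilde{\psi}}
\newcommand{\re}{\operatorname{Re}}
\title[The Donnelly--Fefferman theorem on pseudoconvex domains]{The Berezin
transform and the Donnelly--Fefferman theorem on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

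\begin{abstract}
Donnelly and Fefferman proved that the Bergman metric of a smooth bounded
strongly pseudoconvex domain in $\C^n$ has no non-zero $L^2$ harmonic
$(p,q)$-forms when $p+q\neq n$, and an infinite dimensional space of them when
$p+q=n$. We prove that this holds on every smooth bounded pseudoconvex domain.
For the vanishing part a Lipschitz boundary is enough. The main tool is a
second order estimate for a Berezin transform. We also show that the spectral
gap behind the original theorem, and with it K\"ahler hyperbolicity of the
Bergman metric, fails on a real analytic pseudoconvex domain in $\C^3$ and on
a smooth pseudoconvex domain in $\C^2$.
\end{abstract}
\maketitle

The spaces of square integrable harmonic forms for the Bergman metric are
biholomorphic invariants of a bounded domain in $\C^n$. In bidegree $(n,0)$ one
recovers the Bergman space. The basic result about the other bidegrees is due
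to Donnelly and Fefferman \cite{DonnellyFefferman83}: on a smooth bounded
strongly pseudoconvex domain the space of harmonic $(p,q)$-forms is zero for
$p+q\neq n$ and infinite dimensional for $p+q=n$.

The extension of this theorem to weakly pseudoconvex domains has been pursued
through a criterion of Gromov \cite{Gromov91}. A complete K\"ahler metric is
called K\"ahler hyperbolic if its K\"ahler form has a bounded primitive. In that
case the Laplacian has a spectral gap outside the middle degree. Donnelly
\cite{Donnelly94,Donnelly97} verified the criterion for the Bergman metrics of
strongly pseudoconvex domains, pseudoconvex domains of finite type in $\C^2$,
locally convexifiable domains of finite type, and homogeneous domains. After
passing to a comparable metric, it also applies to uniformly squeezing domains
\cite{Yeung09} and to domains with bounded intrinsic geometry \cite{Zimmer21}.
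Cao and Xavier \cite{CaoXavier01}, Jost and Zuo \cite{JostZuo00}, and McNeal
\cite{McNeal02} proved vanishing theorems in which the primitive may grow at a
controlled rate. All of these results need a pointwise estimate for a
primitive, and no suitable estimate is known on a general pseudoconvex domain.
To our knowledge, it has remained open whether the Donnelly--Fefferman theorem
holds on all smooth bounded pseudoconvex domains, even for real analytic
boundaries in $\C^3$.

Our approach comes from the work of \v{C}u\v{c}kovi\'c and \c{S}ahuto\u{g}lu
\cite{CuckovicSahutoglu21} on Toeplitz operators. They read off the regularity
of a Berezin transform from the location of the mass of the probability
measures $|k_z|^2dV$, where $k_z$ is the normalized Bergman kernel. When the
mass concentrates, the Berezin transform of a function stays close to the
function. They also show that the mass can spread along an analytic disc in the
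boundary. We apply their point of view in the direction transversal to the
boundary, where estimates of B{\l}ocki \cite{Blocki05} and Chen \cite{Chen17}
limit the spreading. We apply it to the first derivatives of the kernel as well
as to the kernel itself. The outcome is that the Berezin transform of a
suitable exhaustion function has a small complex Hessian in the Bergman metric
(see Proposition \ref{PropBerezin}). This allows us to integrate by parts twice
instead of once, so that no primitive of the K\"ahler form has to be estimated.

In this way we obtain the Donnelly--Fefferman theorem on all smooth bounded
pseudoconvex domains (see Theorems \ref{ThmVanishing} and \ref{ThmMiddle} and
Corollary \ref{CorDF}). We also show that Gromov's criterion cannot give this
result, because on such domains there need not be a spectral gap (see Theorem
\ref{ThmNoGap}).

Section \ref{SecResults} contains the definitions and the statements. Theorems
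\ref{ThmVanishing} and \ref{ThmMiddle} are proved in Section \ref{SecProofs}.
The two examples that make up Theorem \ref{ThmNoGap} are given in Section
\ref{SecExamples}.

\section{Preliminaries and Results}\label{SecResults}

Let $\D$ be a bounded domain in $\C^n$. We write $\delta$ for the distance to
$b\D$, $dV$ for the Lebesgue measure, and $\|\cdot\|$ for the norm of
$L^2(\D)=L^2(\D,dV)$. Let $P$ be the orthogonal projection onto the Bergman
space $A^2(\D)$, let $K$ be the Bergman kernel, and put
$k_z=K(\cdot,z)/\sqrt{K(z,z)}$. The Berezin transform of a function $\phi$ is
\[\widetilde{\phi}(z)=\int_{\D}\phi\,|k_z|^2dV,\]
provided that the integral converges. The Bergman metric has the K\"ahler form
$\omega=i\ddb\log K(z,z)$. The length of a vector $X$ at $z$ satisfies
\begin{equation}\label{EqnMetric}
|X|_{\omega}^2=\sum_{j,l}\frac{\partial^2\log K(z,z)}{\partial z_j\partial\zb_l}
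X_j\overline{X}_l
=\frac{\sup\{|df_z(X)|^2:f\in A^2(\D),\ f(z)=0,\ \|f\|\leq 1\}}{K(z,z)}.
\end{equation}
For a form $\alpha$ we put
$\|\alpha\|^2_{\omega}=\int_{\D}|\alpha|^2_{\omega}dV_{\omega}$, where
$dV_{\omega}=\omega^n/n!$. The adjoint $\dbar^*$ and the Laplacian
$\Box=\dbar\dbar^*+\dbar^*\dbar$ are taken with respect to $\omega$. We study
the spaces
\[\Hc^{p,q}(\D)=\{\alpha \text{ a smooth $(p,q)$-form on }\D:
\Box\alpha=0,\ \|\alpha\|_{\omega}<\infty\}.\]
Standard facts about the Bergman kernel can be found in \cite{JarnickiPflug13},
and those about complete K\"ahler manifolds in \cite{Demailly12,Gromov91}.

\begin{definition}[\cite{Chen17}]
A bounded domain $\D$ has \textit{positive hyperconvexity index} if there is a
continuous plurisubharmonic function $\rho$ on $\D$ such that
$0<-\rho\leq C\delta^a$ for some $a,C>0$.
\end{definition}

Bounded pseudoconvex domains have this property if the boundary is
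$C^2$-smooth \cite{DiederichFornaess77} or just Lipschitz \cite{Harrington08}.
A domain with this property is hyperconvex, so its Bergman metric is complete
\cite{BlockiPflug98,Herbort99}. Our main result is the following.

\begin{theorem}\label{ThmVanishing}
Let $\D$ be a bounded pseudoconvex domain in $\C^n$ with Lipschitz boundary or,
more generally, a bounded domain with positive hyperconvexity index. Then
$\Hc^{p,q}(\D)=0$ whenever $p+q\neq n$.
\end{theorem}

In the middle degree a local hypothesis is enough. Ohsawa \cite{Ohsawa89}
proved infinite dimensionality of the middle $L^2$ $\dbar$-cohomology under a
hypothesis of this kind, and the next theorem is a version of his result for
harmonic forms. We include a proof because we cannot assume that $\dbar$ has
closed range.

\begin{theorem}\label{ThmMiddle}
Let $\D$ be a bounded hyperconvex domain in $\C^n$. Assume that $b\D$ is
$C^{\infty}$-smooth and strongly pseudoconvex near one of its points. Then
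$\Hc^{p,q}(\D)$ is infinite dimensional whenever $p+q=n$.
\end{theorem}

On a smooth bounded domain, a boundary point at maximal distance from the
origin is strongly pseudoconvex. So the two theorems together give the
following.

\begin{corollary}\label{CorDF}
Let $\D$ be a $C^{\infty}$-smooth bounded pseudoconvex domain in $\C^n$. Then
\[\dim\Hc^{p,q}(\D)=\begin{cases}0&\text{if }p+q\neq n,\\
\infty&\text{if }p+q=n.\end{cases}\]
\end{corollary}

Next we turn to the quantitative form of the vanishing theorem.

\begin{definition}
The Bergman metric of $\D$ has a \textit{spectral gap in bidegree $(p,q)$} if
there is $C>0$ such that
\[\|\alpha\|^2_{\omega}\leq
C\left(\|\dbar\alpha\|^2_{\omega}+\|\dbar^*\alpha\|^2_{\omega}\right)\]
for all smooth compactly supported $(p,q)$-forms $\alpha$ on $\D$.
\end{definition}

The best constant $C$ is a biholomorphic invariant. Gromov's theorem
\cite{Gromov91} says that if $\omega$ is complete and $\omega=d\eta$ with
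$|\eta|_{\omega}$ bounded, then there is a spectral gap whenever $p+q\neq n$.
By \cite{Donnelly97} this is the case on pseudoconvex domains of finite type in
$\C^2$. The form $\partial\log K(z,z)$ is known to be unbounded on some
pseudoconvex domains (see \cite{Donnelly97,Zimmer21}), but that alone does not
exclude a gap. The next theorem shows that in Donnelly's result one can neither
raise the dimension nor drop the finite type condition.

\begin{theorem}\label{ThmNoGap}
The Bergman metric has no spectral gap in bidegree $(n,1)$, and hence is not
K\"ahler hyperbolic, on
\begin{itemize}
\item[i.] the bounded pseudoconvex domain with real analytic boundary
\[\left\{(z_1,z_2,w)\in\C^3:|w|^2+|z_1^4+z_2^4|^2+(|z_1|^2+|z_2|^2)^5<1\right\},\]
\item[ii.] some $C^{\infty}$-smooth bounded pseudoconvex complete Hartogs
domain in $\C^2$.
\end{itemize}
\end{theorem}

If the unreduced $L^2$ $\dbar$-cohomology vanished in bidegrees $(n,1)$ and
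$(n,2)$, there would be a gap in bidegree $(n,1)$. So Theorem
\ref{ThmVanishing} does not extend to unreduced cohomology. That cohomology is
the same for comparable metrics. Hence on these two domains no K\"ahler metric
comparable to the Bergman metric is K\"ahler hyperbolic.

\section{Proofs of Theorems}\label{SecProofs}

Until the proof of Theorem \ref{ThmMiddle}, $\D$ is a bounded domain with
positive hyperconvexity index, and $C$ denotes constants that depend only on
$\D$ and on fixed auxiliary choices. Let $\varrho$ be the relative extremal
function of a fixed closed ball in $\D$. It is continuous and plurisubharmonic,
$-1\leq\varrho<0$, and $|\varrho|\leq C\delta^a$ for some $a>0$ (see
\cite{Chen17}). We put
\[\psi=3-\log|\varrho|.\]
Then $\psi$ is a continuous exhaustion function and $\log\psi\geq 1$. Since
$1/V(\D)\leq K(z,z)\leq C\delta(z)^{-2n}$, we have
\begin{equation}\label{EqnPotential}
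|\log K(z,z)|\leq C\psi(z)\quad\text{for }z\in\D.
\end{equation}

Let $G_z$ be the pluricomplex Green function of $\D$ with pole at $z$, and let
$U_z=\{G_z<-1\}$. We will use three known results.

First, Chen \cite{Chen17}, extending work of B{\l}ocki \cite{Blocki05}, proved
that for every $z\in\D$,
\[U_z\subset\left\{C^{-1}|\varrho(z)|\big(1+|\log|\varrho(z)||\big)^{-1}
<|\varrho|<C|\varrho(z)|\big(1+|\log|\varrho(z)||\big)^{n}\right\}.\]
In our notation this gives
\begin{equation}\label{EqnGreen}
|\psi-\psi(z)|\leq n\log\psi(z)+C\quad\text{on }U_z.
\end{equation}

Second, Berndtsson and Charpentier \cite{BerndtssonCharpentier00} proved that
$P$ is bounded on $L^2(\D,|\varrho|^{-s}dV)$ for $0<s<1$ (see also
\cite[Section 2]{Chen17}). We take $s=1/2$. Since $P$ is self-adjoint, duality
gives the same bound for the reciprocal weight. Hence, for either sign,
\begin{equation}\label{EqnBC}
\int_{\D}|Pg|^2e^{\pm\psi/2}dV\leq C\int_{\D}|g|^2e^{\pm\psi/2}dV
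\quad\text{for }g\in L^2(\D).
\end{equation}

The third result is the $\dbar$-estimate of Donnelly and Fefferman, in the form
for non-smooth weights given in \cite{Blocki05}. Let $\varphi$ and $G<0$ be
plurisubharmonic on $\D$. Let $v$ be a $\dbar$-closed $(0,1)$-form with
$L^2_{loc}$ coefficients such that
$i\overline{v}\wedge v\leq H\,i\ddb(-\log(-G))$, where $H\geq0$ is locally
bounded. Then $\dbar u=v$ has a solution with
\begin{equation}\label{EqnDbar}
\int_{\D}|u|^2e^{-\varphi}dV\leq C\int_{\D}He^{-\varphi}dV,
\end{equation}
where $C$ is an absolute constant. The following consequence is well known (see
\cite{Herbort99,Blocki05}), and we recall the argument.

\begin{lemma}\label{LemJet}
For every $z\in\D$ and $f\in A^2(U_z)$ there exists $F\in A^2(\D)$ such that
$F(z)=f(z)$, $dF_z=df_z$, and $\|F\|\leq C\|f\|_{L^2(U_z)}$.
\end{lemma}
\begin{proof}
Fix a smooth function $\kappa:\mathbb{R}\to[0,1]$ that equals $1$ on
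$(-\infty,-3]$ and $0$ on $[-2,\infty)$. We apply \eqref{EqnDbar} with
\[G=G_z,\quad \varphi=2(n+1)G,\quad v=\dbar(\kappa(G)f),\quad
H=|f|^2\kappa'(G)^2G^2.\]
Since $H$ is supported in $\{-3\leq G\leq-2\}$, the solution satisfies
$\int|u|^2e^{-\varphi}dV\leq C\|f\|^2_{L^2(U_z)}$. Near $z$ the function $u$ is
holomorphic and $e^{-\varphi}\geq c|\cdot-z|^{-2n-2}$ with $c>0$. So $u(z)=0$
and $du_z=0$. As $e^{-\varphi}\geq1$, the function $F=\kappa(G)f-u$ has the
required properties.
\end{proof}

For $z\in\D$, let $J_z$ be the orthogonal complement in $A^2(\D)$ of the
subspace $\{f:f(z)=0,\ df_z=0\}$. It contains $k_z$. The next lemma locates the
mass of $|h|^2dV$ for every $h\in J_z$. The use of \eqref{EqnBC} in its proof
follows a remark in \cite[Section 2]{Chen17} about the case $h=k_z$.

\begin{lemma}\label{LemMass}
For every $z\in\D$ and $h\in J_z$ we have
\[\|(\psi-\psi(z))h\|\leq C\|h\|\log\psi(z).\]
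\end{lemma}
\begin{proof}
We may assume that $\|h\|=1$. For $f\in A^2(U_z)$ put
$\lambda(f)=\langle F,h\rangle$, where $F$ is any function in $A^2(\D)$ with
$F(z)=f(z)$ and $dF_z=df_z$. The value does not depend on the choice of $F$
because $h\in J_z$. By Lemma \ref{LemJet}, $\lambda$ is a linear functional of
norm at most $C$. Let $g\in A^2(U_z)$ represent $\lambda$, and extend $g$ by
zero to $\D$. Then $\|g\|\leq C$ and $\langle F,g\rangle=\langle F,h\rangle$
for all $F\in A^2(\D)$. That is, $h=Pg$.

Let $\psi_0=\psi-\psi(z)$. Using \eqref{EqnBC} with both signs and then
\eqref{EqnGreen}, we get
\[\int_{\D}e^{|\psi_0|/2}|h|^2dV
\leq C\int_{U_z}\left(e^{\psi_0/2}+e^{-\psi_0/2}\right)|g|^2dV
\leq C\psi(z)^{n/2}.\]
For $t,L\geq0$ we have $t^2\leq L^2+Ce^{-L/4}e^{t/2}$, as one sees by treating
$t\leq L$ and $t>L$ separately. We take $t=|\psi_0|$ and $L=2n\log\psi(z)$, and
integrate against $|h|^2dV$. This gives
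$\|\psi_0h\|^2\leq 4n^2(\log\psi(z))^2+C$. The lemma follows since
$\log\psi\geq1$.
\end{proof}

Derivatives of Berezin transforms of bounded operators were estimated by Coburn
\cite{Coburn05} and by Engli\v{s} and Zhang \cite{EnglisZhang06}. A computation
of the same kind, combined with Lemma \ref{LemMass}, controls the Berezin
transform of the unbounded function $\psi$.

\begin{proposition}\label{PropBerezin}
The Berezin transform $\tpsi$ is a smooth exhaustion function of $\D$, and
\[|\tpsi-\psi|+|\partial\tpsi|_{\omega}+|\ddb\tpsi|_{\omega}\leq C\log\psi
\quad\text{on }\D.\]
\end{proposition}
\begin{proof}
Lemma \ref{LemMass} with $h=k_z$ shows that the map $z\mapsto K(\cdot,z)$ is
locally bounded with values in $L^2(\D,\psi\,dV)$. Its inner product with any
compactly supported continuous function is conjugate holomorphic in $z$, and
such functions are dense. So the map is conjugate holomorphic with values in
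$L^2(\D,\psi\,dV)$. Hence $\tpsi$ is smooth and the differentiations below are
justified.

Fix $z\in\D$ and $X\in\C^n$, and put $\psi_0=\psi-\psi(z)$. For $\zeta\in\C$
near $0$ define
\[g_{\zeta}=\frac{\sqrt{K(z,z)}}{K(z,z+\overline{\zeta}X)}\,
K(\cdot,z+\overline{\zeta}X)\quad\text{and}\quad
h=\frac{\partial g_{\zeta}}{\partial\zeta}\Big|_{\zeta=0}.\]
Then $g_{\zeta}$ is holomorphic in $\zeta$ and $g_0=k_z$. Since $g_{\zeta}(z)$
is constant, $h(z)=0$, so $h\perp k_z$. If $f\in A^2(\D)$ satisfies $f(z)=0$
and $df_z=0$, then $\langle f,g_{\zeta}\rangle=O(|\zeta|^2)$. Hence $h\in J_z$.

At $\zeta=0$ the function $\|g_{\zeta}\|^2$ equals $1$, its first derivatives
vanish, and its derivative $\partial^2/\partial\zeta\partial\overline{\zeta}$
equals $\|h\|^2$. Furthermore, $\log\|g_{\zeta}\|^2$ differs from
$\log K(z+\overline{\zeta}X,z+\overline{\zeta}X)$ by a harmonic function.
Therefore $\|h\|=|X|_{\omega}$.

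Now consider
\[\Psi(\zeta)=\tpsi(z+\overline{\zeta}X)-\psi(z)
=\frac{\langle\psi_0g_{\zeta},g_{\zeta}\rangle}{\|g_{\zeta}\|^2}.\]
By the preceding paragraph,
\[\Psi(0)=\langle\psi_0k_z,k_z\rangle,\qquad
\Psi_{\zeta}(0)=\langle\psi_0h,k_z\rangle,\qquad
\Psi_{\zeta\overline{\zeta}}(0)
=\langle\psi_0h,h\rangle-\|h\|^2\langle\psi_0k_z,k_z\rangle.\]
By Lemma \ref{LemMass} and the Cauchy--Schwarz inequality, the absolute values
of these three numbers are at most $C\log\psi(z)$ times $1$, $|X|_{\omega}$,
and $|X|^2_{\omega}$, respectively. The vector $X$ is arbitrary and the complex
Hessian of $\tpsi$ is Hermitian, so the estimate follows. In particular,
$\tpsi/\psi\to1$ at $b\D$, and $\tpsi$ is an exhaustion function.
\end{proof}

We can now prove the vanishing theorem. The use of the Lefschetz operator goes
back to Gromov \cite{Gromov91}, and the harmonic series plays a similar role in
\cite{CaoXavier01,JostZuo00}. The new step is the second integration by parts,
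which Proposition \ref{PropBerezin} makes possible.

\begin{proof}[Proof of Theorem \ref{ThmVanishing}]
The Hodge star maps $\Hc^{p,q}(\D)$ isomorphically onto $\Hc^{n-q,n-p}(\D)$, so
we only need to consider degrees less than $n$. The operator
$\omega\wedge\cdot$ and its adjoint are bounded and commute with $\Box$. Hence
the primitive components in the Lefschetz decomposition of an $L^2$ harmonic
form are $L^2$ and harmonic. It is therefore enough to show that a primitive
form $\alpha\in\Hc^{p,q}(\D)$ with $m=p+q<n$ is zero.

By the pointwise Hodge--Riemann relation there is a constant $c\neq0$,
depending only on $n,p,q$, such that
$|\alpha|^2_{\omega}dV_{\omega}=c\,\alpha\wedge\overline{\alpha}\wedge\omega^{n-m}$.
Put
\[T=c\,\alpha\wedge\overline{\alpha}\wedge\omega^{n-m-1}.\]
Then $T$ is a smooth $(n-1,n-1)$-form and
$|T|_{\omega}\leq C|\alpha|^2_{\omega}$. Since $\omega$ is a complete K\"ahler
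metric, $d\alpha=0$. So $dT=0$, and by bidegree $\partial T=\dbar T=0$. For
$\chi\in C^{\infty}_0(\D)$, two applications of Stokes' theorem give
\begin{equation}\label{EqnParts}
\int_{\D}\chi|\alpha|^2_{\omega}dV_{\omega}
=\int_{\D}\chi\,T\wedge i\ddb\log K(z,z)
=\int_{\D}\log K(z,z)\,T\wedge i\ddb\chi.
\end{equation}

Fix a smooth function $\kappa:\mathbb{R}\to[0,1]$ that equals $1$ on
$(-\infty,1]$ and $0$ on $[2,\infty)$. Let
\[\chi_j=\kappa(2^{-j}\tpsi)\quad\text{and}\quad A_j=\{2^j<\tpsi<2^{j+1}\}.\]
By Proposition \ref{PropBerezin}, $\chi_j\in C^{\infty}_0(\D)$ and $\chi_j\to1$
pointwise. The form $\ddb\chi_j$ vanishes outside $A_j$. For large $j$ we have
$\psi\leq2^{j+2}$ on $A_j$. So \eqref{EqnPotential} and Proposition
\ref{PropBerezin} imply that, on $A_j$,
\[|\log K(z,z)|\leq C2^j\quad\text{and}\quad
|\ddb\chi_j|_{\omega}\leq C(j2^{-j}+j^24^{-j})\leq Cj2^{-j}.\]
Then \eqref{EqnParts} yields
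\[\int_{\D}\chi_j|\alpha|^2_{\omega}dV_{\omega}
\leq Cj\int_{A_j}|\alpha|^2_{\omega}dV_{\omega}.\]
The left hand side tends to $\|\alpha\|^2_{\omega}$. Hence
$\int_{A_j}|\alpha|^2_{\omega}dV_{\omega}\geq\|\alpha\|^2_{\omega}/(2Cj)$ for
all large $j$. The sets $A_j$ are disjoint, so the sum of these integrals is
finite. Since $\sum1/j=\infty$, we conclude that $\alpha=0$.
\end{proof}

\begin{remark}
When $pq=0$ the form $T$ is positive and there is a shorter argument. The form
$\dbar|z|^2$ is bounded in the Bergman metric, so Stokes' theorem on complete
manifolds gives $\int T\wedge i\ddb|z|^2=0$, and hence $T=0$. The difficulty
begins with $(1,1)$-forms in $\C^3$, where $T$ has no sign. This is why we need
a two-sided bound for $\ddb\tpsi$. We do not know whether Theorem
\ref{ThmVanishing} holds on every bounded hyperconvex domain.
\end{remark}

We finish the section with the middle degree. The correction term in the proof
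below is modeled on Rumin's construction for contact manifolds \cite{Rumin94}.

\begin{proof}[Proof of Theorem \ref{ThmMiddle}]
The space $\Hc^{n,0}(\D)$ is isomorphic to $A^2(\D)$, and $\Hc^{0,n}(\D)$ is
its conjugate. So we assume that $p,q\geq1$ and $p+q=n$.

It is enough to find smooth $\dbar$-closed $L^2$ forms $\alpha_j$ of type
$(p,q)$ and $\beta_j$ of type $(q,p)$, $j=1,2,\ldots$, such that
\begin{equation}\label{EqnDual}
\int_{\D}\alpha_j\wedge\beta_l=\begin{cases}1&\text{if }j=l,\\
0&\text{if }j\neq l.\end{cases}
\end{equation}
Indeed, $\alpha_j$ differs from its projection onto $\Hc^{p,q}(\D)$ by an $L^2$
limit of forms $\dbar\gamma$ with $\gamma$ smooth and compactly supported. For
such $\gamma$ we have $\int\dbar\gamma\wedge\beta_l=0$. So the projections also
satisfy \eqref{EqnDual} and are linearly independent.

We choose affine coordinates centered at the given boundary point and a local
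defining function $r$ such that $\partial r(0)=dz_n$ and
\[\ddb r(0)\equiv\sum_{j<n}dz_j\wedge d\zb_j\quad\text{modulo }dz_n,d\zb_n.\]
Let $U$ be a small neighborhood of $0$. By Diederich's estimates
\cite{Diederich70} and the localization of the Bergman metric on pseudoconvex
domains \cite{DiederichFornaessHerbort84}, $\omega$ is comparable on $\D\cap U$
to $\delta^{-1}i\ddb|z|^2+\delta^{-2}i\partial r\wedge\dbar r$. Thus
\[|dz_j|^2_{\omega}\leq C\delta,\qquad|\partial r|^2_{\omega}\leq C\delta^2,
\qquad dV_{\omega}\leq C\delta^{-n-1}dV.\]
Let $\mathcal{I}$ be the ideal of smooth forms on $U$ generated by $\partial r$
and $\dbar r$. By these inequalities, an $n$-form in $\mathcal{I}$ with compact
support in $U$ is square integrable on $\D$.

The forms $dz_1,\ldots,dz_{n-1},\partial r$ are a frame on $U$, and $i\ddb r$
is positive on the rank $n-1$ bundle $\ker\partial r$. By the linear Lefschetz
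isomorphism on this bundle, multiplication by $\ddb r$ maps $(p-1,q-1)$-forms
modulo $\mathcal{I}$ bijectively onto $(p,q)$-forms modulo $\mathcal{I}$. So
for each smooth $(p,q-1)$-form $a$ on $U$ there is a unique smooth
$(p-1,q-1)$-form $b(a)$, not involving $dz_n$ or $d\zb_n$, such that
$\dbar a-\ddb r\wedge b(a)\in\mathcal{I}$. We define
\[S(a)=\dbar\big(a+\partial r\wedge b(a)\big)
=\dbar a-\ddb r\wedge b(a)-\partial r\wedge\dbar b(a).\]
Then $S$ is a differential operator, and $S(a)$ is a $\dbar$-closed form in
$\mathcal{I}$. We define $S(a')$ for $(q,p-1)$-forms $a'$ in the same way. The
form $\partial r\wedge S(a')$ is a multiple of
$\partial r\wedge\dbar r=\partial r\wedge dr$, so it pulls back to zero on
$b\D$. Hence, for compactly supported $a$ and $a'$, Stokes' theorem gives
\begin{equation}\label{EqnBoundary}
\int_{\D}S(a)\wedge S(a')=\int_{b\D}a\wedge S(a').
\end{equation}

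Let $\sigma=dz_2\wedge\cdots\wedge dz_p\wedge d\zb_{p+1}\wedge\cdots\wedge
d\zb_{n-1}$, where empty products equal $1$, and put
\[a_0=dz_1\wedge\sigma,\qquad a_0'=\zb_1^2\,dz_1\wedge\overline{\sigma}.\]
Then $\dbar a_0'=-2\zb_1\,dz_1\wedge d\zb_1\wedge\overline{\sigma}$. So
$b(a_0')=-2\zb_1b_1$, where $b_1$ is smooth and $b_1(0)=\overline{\sigma}$.
Therefore $S(a_0')(0)=2\,dz_n\wedge d\zb_1\wedge\overline{\sigma}$. It follows
that the pull-back of $a_0\wedge S(a_0')$ to $b\D$ is non-zero at $0$. After
shrinking $U$, it vanishes nowhere on $b\D\cap U$.

Choose disjoint balls $B_j\Subset U$ centered on $b\D$, and functions
$\chi_j\in C^{\infty}_0(B_j)$ equal to $1$ near the centers. Then choose
$\phi_j\in C^{\infty}_0(B_j)$, supported in the interior of $\{\chi_j=1\}$,
with $\int_{b\D}\phi_ja_0\wedge S(a_0')=1$. By \eqref{EqnBoundary}, the forms
$\alpha_j=S(\phi_ja_0)$ and $\beta_j=S(\chi_ja_0')$ satisfy \eqref{EqnDual}.
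\end{proof}

\section{Two Examples}\label{SecExamples}

Examples \ref{ExampleC3} and \ref{ExampleC2} prove the two parts of Theorem
\ref{ThmNoGap}. In both, we compare the domain with an unbounded model that is
fibered by algebraic curves. The holomorphic differentials on these curves keep
the Bergman metric from degenerating along them.

\begin{example}\label{ExampleC3}
Let $Q(z)=z_1^4+z_2^4$ and
\[\D=\{(z,w)\in\C^2\times\C:|w|^2+|Q(z)|^2+|z|^{10}<1\}.\]
The defining polynomial is plurisubharmonic and its radial derivative is
positive away from the origin. So $\D$ is a bounded pseudoconvex domain with
real analytic boundary. Assume that there is a spectral gap in bidegree
$(3,1)$. On $(2,0)$-forms the map $\eta\mapsto\omega\wedge\eta$ commutes with
$\Box$ and is a constant multiple of a pointwise isometry. Hence
\begin{equation}\label{EqnGap}
\|\eta\|^2_{\omega}\leq C\|\dbar\eta\|^2_{\omega}
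\end{equation}
for all smooth compactly supported $(2,0)$-forms $\eta$. We will derive a
contradiction.

For $\tau>0$ the substitution $z=\tau^{-1/8}Z$, $w=1-W/(2\tau)$ identifies $\D$
with
\[\D_{\tau}=\left\{(Z,W):\re W>|Q(Z)|^2+\tau^{-1/4}|Z|^{10}
+\frac{|W|^2}{4\tau}\right\}.\]
So \eqref{EqnGap} holds on every $\D_{\tau}$ with the same constant. As
$\tau\to\infty$ these domains increase to $\D_{\infty}=\{\re W>|Q(Z)|^2\}$. By
Ramadanov's theorem on increasing unions (see \cite{JarnickiPflug13}), their
Bergman kernels converge to that of $\D_{\infty}$, locally uniformly with all
derivatives.

Next we compactify the level curves of $Q$. Let
$B=\{(s,W)\in\C^2:\re W>|s|^2\}$, which is biholomorphic to the ball, and let
$\omega_B$ be its Bergman metric. Put $Y=B\setminus\{s=0\}$ and
\[M=\{([Z_0:Z_1:Z_2],s,W)\in\mathbb{P}^2\times Y:Z_1^4+Z_2^4=sZ_0^4\}.\]
The projection $\Pi:M\to Y$ is a proper holomorphic submersion whose fibers are
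smooth quartics. Setting $Z_0=1$ and $s=Q(Z)$ identifies
$M_0=M\setminus\{Z_0=0\}$ with $\D_{\infty}\setminus\{Q=0\}$. Square integrable
holomorphic $3$-forms extend across analytic hypersurfaces. Hence
$\D_{\infty}$, $M_0$, and $M$ carry the same space of such forms.

We claim that this space defines a smooth positive definite Bergman metric
$\omega_M$ on all of $M$. For a polynomial $\ell$ of degree at most one,
consider
\[F_{\ell}=\frac{\ell(Z)}{(W+1)^2}\,dZ_1\wedge dZ_2\wedge dW
=\frac{1}{(W+1)^2}\,\frac{\ell(Z)\,dZ_1}{4Z_2^3}\wedge ds\wedge dW.\]
On each fiber $\ell\,dZ_1/Z_2^3$ is a holomorphic differential. Its divisor is
cut out by the projective line corresponding to $\ell$. By homogeneity, the
square of its $L^2$ norm is at most $C_{\ell}(|s|^{-1}+|s|^{-1/2})$. The
integral of this bound over $\{|s|^2<\re W\}$ is $O(|W+1|^{3/4})$, so
$F_{\ell}$ is square integrable.

The forms $F_{\ell}$ have no common zero on $M$, so $\omega_M$ is a smooth
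closed semi-positive form. At each point some $F_{\ell}$ vanishes to exactly
first order along the fiber. By \eqref{EqnMetric}, read in local coordinates,
$\omega_M$ is then positive on non-zero vectors tangent to the fibers.
Furthermore, let $x\in M$ and let $g:B\to\mathbb{D}$ be holomorphic with
$g(\Pi(x))=0$. Testing \eqref{EqnMetric} with the product of $g\circ\Pi$ and
the normalized kernel at $x$ gives $|X|_{\omega_M}\geq|dg(\Pi_*X)|$. The
Carath\'eodory metric of $B$ is a constant multiple of its Bergman metric, so
\begin{equation}\label{EqnBase}
\omega_M\geq c\,\Pi^*\omega_B
\end{equation}
for some $c>0$. This proves the claim.

Letting $\tau\to\infty$, we now see that \eqref{EqnGap} holds for the metric
$\omega_M$ and forms with compact support in $M_0$. There are cutoff functions
that vanish near a given smooth complex hypersurface and tend to $1$ in
$W^{1,2}_{loc}$. So \eqref{EqnGap} holds for all smooth forms with compact
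support in $M$. We apply it to
\[\eta=(f\circ\Pi)\eta_0,\quad\text{where }\eta_0=\Pi^*(ds\wedge dW)
\text{ and }f\in C^{\infty}_0(Y).\]
The measure $|\eta_0|^2_{\omega_M}dV_{\omega_M}$ is a constant multiple of
$\eta_0\wedge\overline{\eta}_0\wedge\omega_M$. All the fibers have the same
finite positive area, because $\omega_M$ is closed and $Y$ is connected. Hence
$\Pi$ pushes this measure forward to a positive constant multiple of the
Lebesgue measure on $Y$. Using \eqref{EqnBase} we get
\[\int_B|f|^2dV\leq C\int_B|\dbar f|^2_{\omega_B}dV.\]
By cutting off near $\{s=0\}$, we extend this inequality to all
$f\in C^{\infty}_0(B)$. Since $\omega_B$ is complete, there are
$\chi_j\in C^{\infty}_0(B)$ with $0\leq\chi_j\leq1$, $\chi_j\to1$, and
$\sup|d\chi_j|_{\omega_B}\to0$. Taking $f=\chi_jh$ with $h\in A^2(B)$, we find
that $h=0$. This is a contradiction because $A^2(B)\neq\{0\}$.
\end{example}

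The second example uses the dependence of the Fourier modes of a Hartogs domain
on a magnetic flux modulo integers. Christ and Fu \cite{ChristFu05} used this
effect in their study of the $\dbar$-Neumann problem.

\begin{example}\label{ExampleC2}
First we construct the domain. Let $Q(Z)=Z^4-1$ and
\[E_j=\{Z\in\C:1/j<|Q(Z)|<j\}\quad\text{for }j\geq2.\]
These sets contain $\{|Z|\leq1/2\}$ and increase to $\C\setminus\{Q=0\}$. Fix a
smooth convex function $\theta$ on $\mathbb{R}$ such that
$\theta(t)\geq\max\{t,0\}$, with equality for $|t|\geq1$.

Choose real affine functions $\ell_j$ on $\C$, each exceeding $1$ somewhere in
the unit disc $\mathbb{D}$, such that the caps
$\Gamma_j=\overline{\mathbb{D}}\cap\{\ell_j\geq-1\}$ are pairwise disjoint.
Choose $z_j\in\mathbb{D}$ and $r_j>0$ so that
$z_j+r_jE_j\subset\mathbb{D}\cap\{\ell_j>1\}$. If the constant $L_j$ is large
enough, then the subharmonic function
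\[u_j(z)=\log\left|Q\left(\frac{z-z_j}{r_j}\right)\right|^2+L_j\ell_j(z)\]
is at least $1$ on $z_j+r_jE_j$ and at most $-1$ on
$\overline{\mathbb{D}}\setminus\Gamma_j$. The functions $\theta(u_j)$ are
smooth, subharmonic, and non-negative on $\C$. We take positive integers $N_j$,
divisible by $6$, so large that $\sum_jN_j^{-1}\theta(u_j)$ converges in
$C^{\infty}(\C)$. Then we define
\[\Phi(z)=\theta\big(-\log(4-|z|^2)\big)+\sum_{j\geq2}\frac{\theta(u_j(z))}{N_j},
\qquad\D=\{(z,w)\in\C^2:|z|<2,\ |w|^2<e^{-\Phi(z)}\}.\]
Since $\Phi$ is non-negative and subharmonic, $\D$ is bounded and pseudoconvex.
Near $|z|=2$ it has the defining function
$|w|^2\exp(\sum_jN_j^{-1}\theta(u_j))+|z|^2-4$. So its boundary is
$C^{\infty}$-smooth.

Fix $j$ and write $N=N_j$. The first term of $\Phi$ vanishes on
$\overline{\mathbb{D}}$. Hence $\Phi\geq u_j/N$, with equality on
$z_j+r_jE_j$. Let $H$ be a complex affine function with $2\re H=L_j\ell_j/N$.
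In the coordinates $Z=(z-z_j)/r_j$ and $W=we^{H(z)}$, the domain $\D$ becomes a
complete Hartogs domain $\D_j$ such that
\[\D_j\subset\{(Z,W)\in\C^2:t<1\},\quad\text{where }t=|W|^2|Q(Z)|^{2/N}.\]
The two sets coincide over $E_j$. In what follows the constants $c,C>0$ do not
depend on $j$.

Next we estimate the Bergman metric of $\D_j$ at a point $x=(Z',W')$ with
$|Z'|\leq1/4$. The map $(Z,W)\mapsto(Z,WQ(Z)^{1/N})$ takes the part of $\D_j$
over $\{|Z|<1/2\}$ biholomorphically onto $\{|Z|<1/2\}\times\mathbb{D}$. The
modulus of its Jacobian lies between $1/2$ and $2$. Comparison with this
product gives
\begin{equation}\label{EqnUpper}
K_{\D_j}(x,x)\leq C(1-t(x))^{-2}.
\end{equation}
Let $\Lambda$ be the set of positive integers $m$ such that $m/N=k+\gamma$ with
$k\in\mathbb{Z}$ and $2/3\leq\gamma<5/6$. For $m\in\Lambda$ put
$f_m=(Z-Z')Q(Z)^kW^{m-1}$. These functions vanish at $x$ and are mutually
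orthogonal on $\D_j$. Moreover,
\[\|f_m\|^2_{L^2(\D_j)}\leq\frac{\pi}{m}\int_{\C}|Z-Z'|^2|Q(Z)|^{-2\gamma}dV(Z)
\leq\frac{C}{m}.\]
Here $\gamma<5/6$ controls the integral near the zeros of $Q$, and
$\gamma\geq2/3$ controls it near infinity. For $X=(X_1,X_2)$ we have
$|(df_m)_x(X)|^2\geq c\,t(x)^{m-1}|X_1|^2$. So \eqref{EqnMetric} and
\eqref{EqnUpper} imply that
\[|X|^2_{\omega}\geq c|X_1|^2(1-t(x))^2\sum_{m\in\Lambda}m\,t(x)^{m-1}.\]
The set $\Lambda$ is periodic with density $1/6$, so
$(1-t)^2\sum_{m\in\Lambda}mt^{m-1}\to1/6$ as $t\to1$. Therefore there is
$t_j<1$ such that
\begin{equation}\label{EqnDZ}
|dZ|^2_{\omega}\leq C\quad\text{on }\{|Z|\leq1/4,\ t_j\leq t<1\}.
\end{equation}
On the compact set $\{|Z|\leq1/4,\ t\leq t_j\}$ we have
$|dZ|^2_{\omega}\leq R_j$ for some number $R_j$.

Now assume that $\D$ has a spectral gap in bidegree $(2,1)$. The metric is
complete, so the gap gives a solution of the $\dbar$-equation for
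$\dbar$-closed $L^2$ forms of type $(2,1)$, with the same constant on every
$\D_j$. In coordinates this means that, for every $\dbar$-closed $(0,1)$-form
$v$ on $\D_j$ with $\int|v|^2_{\omega}dV<\infty$, there is $f$ such that
\begin{equation}\label{EqnSolve}
\dbar f=v\quad\text{and}\quad
\int_{\D_j}|f|^2dV\leq C\int_{\D_j}|v|^2_{\omega}dV.
\end{equation}
Fix $\phi\in C^{\infty}_0(\{|Z|<1/4\})$, independent of $j$, with
$\int\phi\,dV\neq0$. This time we take $m=kN$ with $k$ a positive integer, and
\[v=\phi(Z)Q(Z)^kW^{m-1}d\overline{Z}.\]
Integrating over the fibers and using \eqref{EqnDZ}, we get
\[\int_{\D_j}|v|^2_{\omega}dV\leq\frac{\pi}{m}\left(C+R_jt_j^m\right)
\int_{\C}|\phi|^2dV.\]
We choose $k$ so large that $R_jt_j^m\leq1$. The solution $f$ in
\eqref{EqnSolve} is smooth, and it is holomorphic in $W$. For $Z\in E_j$ write
the coefficient of $W^{m-1}$ in its Taylor series as $Q(Z)^kg_j(Z)$. Then
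\[\frac{\partial g_j}{\partial\overline{Z}}=\phi\text{ on }E_j
\quad\text{and}\quad
\frac{\pi}{m}\int_{E_j}|g_j|^2dV\leq\int_{\D_j}|f|^2dV\leq\frac{C}{m}.\]

Hence the functions $g_j$, extended by zero, are bounded in $L^2(\C)$. A weak
limit $g\in L^2(\C)$ of a subsequence satisfies
$\partial g/\partial\overline{Z}=\phi$ away from the four zeros of $Q$. Isolated
singularities of square integrable holomorphic functions are removable, so the
equation holds on $\C$. Near infinity $g$ is holomorphic and square integrable,
so $g(Z)=O(|Z|^{-2})$. Stokes' theorem on large discs now gives
$\int\phi\,dV=0$, which contradicts the choice of $\phi$. Therefore $\D$ has no
spectral gap in bidegree $(2,1)$.
\end{example}

\end{document}
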